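\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\B}{\mathbf{B}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\LL}{\mathscr{L}}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{A short proof of Artin vanishing for affinoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of Hansen's theorem that the geometric \'etale
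cohomology of a Zariski-constructible sheaf on an affinoid $X$ in
characteristic zero is finite and vanishes above the dimension of $X$, for
coefficients prime to the residue characteristic. The vanishing is deduced
from the case of local systems by a Mayer--Vietoris sequence and the
K\"unneth formula, and the argument works in every characteristic. The
finiteness is proved by fibering in discs. Neither part uses resolution of
singularities or the algebraicity of Zariski-constructible sheaves.
\end{abstract}

\tableofcontents

\section{Introduction}

The \'etale cohomology of a $d$-dimensional variety over a separably closed
field can be nonzero up to degree $2d$. For affine varieties, a classical
theorem cuts this range in half.

\begin{thm}[Artin, Corollaire XIV.3.2 in \cite{SGA4}]\label{artin}
A torsion \'etale sheaf on a $d$-dimensional affine scheme of finite type over
a separably closed field has no cohomology in degrees greater than $d$.
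\end{thm}

The same statement for affinoid rigid spaces is false for arbitrary torsion
sheaves, and Hansen \cite{Han17} proposed the following restriction. An \'etale
sheaf of $\Z/n\Z$-modules on a rigid space is \emph{Zariski-constructible} if
it is locally constant with finite stalks along each member of some locally
finite stratification by Zariski locally closed subsets. We prove the
following result.

\begin{thm}\label{main}
Let $C$ be a complete algebraically closed nonarchimedean field, and let $n$
be an integer invertible in its residue field. Let $\F$ be a
Zariski-constructible sheaf of $\Z/n\Z$-modules on an affinoid rigid space $X$
over $C$.

\emph{i.} We have $H^i(X,\F)=0$ for all $i>\dim X$.

\emph{ii.} If $C$ has characteristic zero, then $H^i(X,\F)$ is finite for all
$i$.
\end{thm}

Hansen's main theorem \cite[Theorem 1.3]{Han17} is the case where
$C=\widehat{\overline K}$ for a complete discretely valued field $K$ of
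characteristic zero and $(X,\F)$ is defined over $K$. (Extension of the ground
field preserves both dimension and Zariski-constructibility.) Part i is
\cite[Conjecture 1.2]{Han17}.

Let us recall what was known. Berkovich \cite[\S6]{Ber96} proved the vanishing
in algebraizable situations. Hansen's proof starts by extending finite \'etale
covers across arbitrary nowhere-dense analytic subsets of normal spaces, which
takes embedded resolution of singularities together with theorems of
Bartenwerfer, Kiehl and L\"utkebohmert. This leaves constant coefficients on
singular affinoids, where he applies Gabber's affine Lefschetz theorem and a
finiteness theorem of Berkovich. Bhatt and Mathew \cite[Theorem 7.3]{BM21}
later proved vanishing on the scheme $\Spec\OO(X)$ by arc-descent, and Gabber
and Zavyalov \cite{GZ} did so by partial algebraization, for all torsion
coefficients. Either result gives part i for every $C$ of characteristic zero,
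but only after the extension theorem has been used to show that $\F$ comes
from $\Spec\OO(X)$. In characteristic $p$ this algebraicity fails. There
Gabber and Zavyalov obtained the vanishing in degree $2\dim X>0$, and to our
knowledge part i is new. The statement of part ii is not new: finiteness
theorems in characteristic zero, for wider classes of sheaves, go back to
Huber \cite{Hub98a,Hub98b}.

Our proof of the vanishing never examines how $\F$ degenerates. One may assume
that $X$ is a $d$-dimensional ball and that $\F$ is the extension by zero of a
local system on $\{f\neq0\}$. Any given cohomology class dies on a small tube
$\{|f|\le r\}$. On the two smooth affinoids $\{|f|\ge r\}$ and $\{|f|=r\}$ the
sheaf is a local system, and vanishing follows quickly from Theorem
\ref{artin}. Mayer--Vietoris now gives vanishing above degree $d+1$. Since
$\F\boxtimes\F$ is a sheaf of the same kind, the K\"unneth formula removes the
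extra degree. This tensor power trick is taken from Bhatt and Mathew
\cite[\S7]{BM21}. The new point is that the weak bound which it requires can
be had directly on the analytic space.

For finiteness, we fiber the ball in discs. Locally on the base, the zeros of
$f$ can be enclosed in smaller discs on whose boundaries $\F$ has Kummer
monodromy. Each such disc can be closed up to a projective line, and the direct
images to the base are then amenable to induction. The only information about
ramification that we need is the theorem of Gabber and L\"utkebohmert on covers
of a single punctured disc.

Several other ideas are borrowed. The d\'evissage in \S\ref{devissage} follows
Hansen, who credits Nori \cite{Nor02} for the use of resolutions by direct
images from covers. Proposition \ref{lisse} is a case of Berkovich's theorem,
which we reprove. Tubes and Kummer monodromy are used together in
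\cite{Hub98b}, and a Weierstrass projection drives the induction in \cite{GZ}.
Closing up a cover along its boundary is a familiar device of rigid patching,
cf.\ \cite{Gar96}. Proposition \ref{line} is an elementary relative of the
proper direct image theorem of Bhatt and Hansen \cite{BH22}, which we do not
use.

\subsubsection*{Remarks on terminology and conventions.}

Rigid spaces are viewed as adic spaces, and all sheaves and cohomology groups
are \'etale. We fix $C$ and a pseudouniformizer $\varpi\in\OO_C$, and write
$\B^d$ for the closed unit ball. All radii lie in $|C^\times|$, so subsets of
an affinoid such as $\{|f|\le r\}$, $\{|f|\ge r\}$ and $\{|f|=r\}$ are open
affinoids. A \emph{local system} is a locally constant sheaf with finite
stalks.

If $\ell$ is a prime dividing $n$, then $\ell\F$ and $\F/\ell\F$ are
Zariski-constructible and are killed by $n/\ell$ and $\ell$ respectively. It
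therefore suffices to prove Theorem \ref{main} for $n=\ell$. From now on
``sheaf'' means sheaf of modules over the field $\Lambda=\Z/\ell\Z$, where
$\ell$ is invertible in $\OO_C$.

\section{Preliminaries}

\subsection{Facts from \'etale cohomology}

We use the following foundational results. Zariski-constructible sheaves are
overconvergent, since their strata are stable under specialization and
generalization, so (C) applies to them.

\begin{itemize}
\item[(A)] On an affinoid $X$ over $C$, cohomology commutes with filtered
colimits and vanishes above degree $2\dim X$
\cite[Lemma 2.3.13, Corollary 2.8.3]{Hub96}.

\item[(B)] Direct image along a finite map is exact. Along a finite universal
homeomorphism it is an equivalence of \'etale topoi
\cite[Propositions 2.6.4 and 2.3.7]{Hub96}.

\item[(C)] Let $\pi:Y\to S$ be a quasicompact separated map of rigid spaces,
and let $\F$ be an overconvergent sheaf on $Y$. For every geometric point
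$\bar s$ of $S$,
\[
(R^q\pi_*\F)_{\bar s}=H^q(Y_{\bar s},\F),
\]
where $Y_{\bar s}$ is the fiber, taken as a rigid space over the complete
algebraically closed residue field $C(\bar s)$
\cite[Propositions 2.6.1 and 8.2.3]{Hub96}.

\item[(D)] The cohomology of a sheaf on an affinoid over $C$ is unchanged by
extension to a larger complete algebraically closed field
\cite[Theorem 4.1.1]{Hub96}.

\item[(E)] Let $R$ be a flat $\OO_C$-algebra of finite type, with $\varpi$-adic
henselization $R^h$ and completion $\widehat R$. Then
\[
H^i(\Spa\widehat R[\tfrac1\varpi],\Lambda)\cong
H^i(\Spec R^h[\tfrac1\varpi],\Lambda).
\]
This is Huber's comparison theorem for constant coefficients
\cite[\S3.2]{Hub96}. It also follows by combining
\cite[Corollary 3.2.3]{Hub96} with the Fujiwara--Gabber theorem
\cite[Theorem 6.11]{BM21}.
\end{itemize}

The last two facts are needed only for finiteness.

\begin{itemize}
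\item[(F)] A local system on a smooth affinoid over $C$ has finite cohomology
groups \cite[Corollary 5.6]{Ber94}, \cite[Proposition 6.1.1]{Hub96}.

\item[(G)] If $\pi$ is a smooth proper map of rigid spaces, then the sheaves
$R^q\pi_*\Lambda$ are local systems \cite[Corollary 6.2.3]{Hub96}. We use this
only for relative curves.
\end{itemize}

\subsection{D\'evissage of Zariski-constructible sheaves}\label{devissage}

\begin{defn}
Let $Z\subset X$ be Zariski-closed. A sheaf on $X$ is \emph{$Z$-standard} if it
is zero on $Z$ and is a local system on $X\smallsetminus Z$. A sheaf on $\B^d$
is \emph{standard} if it is $V(f)$-standard for some nonzero
$f\in\OO(\B^d)$.
\end{defn}

\begin{lem}\label{standard}
Let $\F$ be a Zariski-constructible sheaf on an affinoid $X$ of dimension
$d\ge1$. There are a standard sheaf $\G$ on $\B^d$, a Zariski-closed subset
$Z\subset X$ of dimension less than $d$, and a long exact sequence
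\[
\cdots\to H^i(\B^d,\G)\to H^i(X,\F)\to H^i(Z,\F|_Z)\to\cdots.
\]
\end{lem}

\begin{proof}
We may assume that $X=\Spa A$ is reduced. Choose a finite map $\tau:X\to\B^d$
by Noether normalization. The stratification for $\F$ is finite and comes from
one of $\Spec A$, and each generic point of $\Spec A$ has a neighborhood lying
in a single stratum. Hence $\F$ is a local system outside a Zariski-closed set
$E$ of dimension less than $d$.

Choose $f\neq0$ vanishing on $\tau(E)$ such that, over $\{f\ne0\}$, the map
$\tau$ is a finite universal homeomorphism followed by a finite \'etale map.
This is possible because such a factorization exists over the generic point of
$\Spec\OO(\B^d)$ and spreads out. (In characteristic zero the first factor is
not needed.) Put $Z=\tau^{-1}V(f)$, and let $\F'\subset\F$ be the extension by
zero of $\F|_{X\smallsetminus Z}$. Then $\G=\tau_*\F'$ is $V(f)$-standard, and
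it has the same cohomology as $\F'$ by (B).
\end{proof}

\begin{lem}\label{resolve}
Let $\LL$ be a local system of constant rank $N$ on a rigid space $U$, and let
$\kappa:Y\to U$ be the finite \'etale cover parametrizing bases of $\LL$. Then
$\LL$ has both a left and a right resolution whose terms are finite direct sums
of copies of $\kappa_*\Lambda$.
\end{lem}

\begin{proof}
The cover is a torsor under $G=\mathrm{GL}_N(\Lambda)$. It defines an exact
functor from finite $\Lambda[G]$-modules to local systems, which sends
$\Lambda^N$ to $\LL$ and $\Lambda[G]$ to $\kappa_*\Lambda$. Every finite
$\Lambda[G]$-module has a left resolution by finite free modules. Since
$\Lambda[G]$ is self-dual, it also has such a right resolution.
\end{proof}

\subsection{Local systems on punctured discs}\label{discs}

In this subsection $C$ has characteristic zero. Nothing here is used in the
proof of vanishing.

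A finite $\Lambda[\mu_m]$-module $M$ defines a local system on $\Gm$ through
the $\mu_m$-torsor $u^m=T$. Let $\K_M$ be its extension by zero to $\PP^1$. A
sheaf on an open subset of $S\times\PP^1$ is \emph{Kummer} (in the coordinate
$T$) if it is isomorphic to the pullback of $\K_M$ for some $m$ and $M$.

\begin{thm}[Gabber, L\"utkebohmert]\label{ret}
Over a complete algebraically closed nonarchimedean field of characteristic
zero, every finite \'etale cover of $\{0<|T|\le1\}$ restricts, on some smaller
punctured disc, to a disjoint union of covers of the form $u^e=T$.
\end{thm}

This is \cite[Theorem 2.2]{Lut93}; see \cite{Ram05} for an elementary proof. It
implies that a local system on a punctured disc is Kummer near the puncture. It
also implies that every local system on the analytic $\Gm$ is Kummer. Indeed, a
finite \'etale cover of $\Gm$ can be filled in over $0$ and $\infty$, so it is
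algebraic by GAGA, and the connected algebraic covers are the covers $u^e=T$.

\begin{lem}\label{spread}
Let $\bar s$ be a geometric point of a rigid space $S$.

\emph{i.} If a local system on $S\times\{|T|=\rho\}$ has Kummer fiber at
$\bar s$, then it is Kummer over some \'etale neighborhood of $\bar s$.

\emph{ii.} Any local system on $S\times\{0<|T|\le\rho_0\}$ is Kummer on
$S'\times\{0<|T|\le\rho\}$ for some $\rho\le\rho_0$ and some \'etale
neighborhood $S'$ of $\bar s$.
\end{lem}

\begin{proof}
For i, apply (C) with $q=0$ to sheaves of homomorphisms. An isomorphism with
$\K_M$ on the fiber, its inverse, and the two identities relating them all
spread to an \'etale neighborhood.

For ii, call the local system $\LL$. Theorem \ref{ret} and part i give $\rho$,
$S'$ and an isomorphism $\phi:\K_M\to\LL$ on $S'\times\{|T|=\rho\}$. Use $\phi$
to glue $\LL$ on $\{0<|T|\le\rho\}$ to $\K_M$ on $\{|T|\ge\rho\}$. The result
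is a local system on $S'\times\Gm$, so all of its geometric fibers are Kummer.
Hence $\mathscr{H}om(\K_M,\LL)$ has Kummer fibers on
$S'\times\{0<|T|\le\rho\}$.

The sections of a Kummer sheaf $\K_{M'}$ over $\{\epsilon\le|T|\le\rho\}$ are
the invariants of $M'$, for every $\epsilon\le\rho$, because the preimage of
this annulus under $u\mapsto u^m$ is connected. By (C), it follows that $\phi$
extends uniquely to each $S'\times\{\epsilon\le|T|\le\rho\}$, and hence to
their union. The same holds for $\phi^{-1}$, and the two extensions are
mutually inverse since the fibers are connected.
\end{proof}

\begin{prop}\label{line}
Let $Z\subset S\times\PP^1$ be the union of $S\times\{\infty\}$ and a closed
subspace of $S\times\B^1$ which is finite \'etale over $S$. If $\F$ is
$Z$-standard and $\pi:S\times\PP^1\to S$ is the projection, then every
$R^q\pi_*\F$ is a local system.
\end{prop}

\begin{proof}
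The claim is \'etale local on $S$. We may thus assume that $S$ is a connected
affinoid and that $Z$ is a disjoint union of sections, each with a coordinate
$t=T-a$ or $t=1/T$. By Lemma \ref{spread}.ii, we may also assume that these
sections have disjoint tubes $\{|t|\le\rho\}$ on which $\F$ is Kummer in $t$.

Let $Y$ be the cover of $(S\times\PP^1)\smallsetminus Z$ parametrizing bases of
$\F$. Over each punctured tube it is a disjoint union of covers $u^e=t$.
Adding the loci $u=0$ gives a finite map $\kappa:\overline Y\to S\times\PP^1$
and an open immersion $j:Y\to\overline Y$. Here $\overline Y$ is a smooth
proper curve over $S$, and $\overline Y\smallsetminus Y$ is a finite disjoint
union of sections.

Local systems are stable under kernels, cokernels and extensions. So (G) and
the sequence
$0\to j_!\Lambda\to\Lambda\to\Lambda_{\overline Y\smallsetminus Y}\to0$ show
that all $R^q\pi_*(\kappa_*j_!\Lambda)$ are local systems. By Lemma
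\ref{resolve} and extension by zero, $\F$ has a right resolution by finite sums
of copies of $\kappa_*j_!\Lambda$. The associated first quadrant spectral
sequence gives the claim.
\end{proof}

\section{Vanishing and finiteness theorems}

Both parts of Theorem \ref{main} are trivial in dimension zero. We prove each
by induction on $d=\dim X$. By Lemma \ref{standard}, in the inductive step we
may assume that $X=\B^d$ and that $\F$ is $V(f)$-standard with $f\ne0$.

\subsection{The reduction step}

We first deduce the vanishing from the following special case, which is proved
in \S\ref{locconst}.

\begin{prop}\label{lisse}
If $V$ is an affinoid \'etale over $\B^d$ and $\LL$ is a local system on $V$,
then $H^i(V,\LL)=0$ for all $i>d$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}.i]
There are two steps.

\textbf{Step One.} \emph{For every $d$ and every standard sheaf $\F$ on $\B^d$,
we have $H^i(\B^d,\F)=0$ for $i>d+1$.}

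Suppose that $\F$ is $V(f)$-standard, and let $\F_s\subset\F$ be the extension
by zero of the restriction of $\F$ to $\{|f|\ge s\}$. These open sets exhaust
$\{f\neq0\}$ as $s\to0$, so $\F=\varinjlim\F_s$. By (A), a given class
$\alpha\in H^i(\B^d,\F)$ comes from $H^i(\B^d,\F_s)$ for some $s$. Fix $r<s$.
Since $\F_s$ is zero on $\{|f|\le r\}$, the class $\alpha$ restricts to zero
there. Now consider the Mayer--Vietoris sequence
\[
H^{i-1}(\{|f|=r\},\F)\to H^i(\B^d,\F)\to
H^i(\{|f|\le r\},\F)\oplus H^i(\{|f|\ge r\},\F).
\]
For $i>d+1$, Proposition \ref{lisse} kills the groups attached to $\{|f|=r\}$
and $\{|f|\ge r\}$. Therefore $\alpha=0$.

\textbf{Step Two.} \emph{In the same situation, $H^i(\B^d,\F)=0$ for $i>d$.}

The sheaf $\F\boxtimes\F$ on $\B^d\times\B^d=\B^{2d}$ is standard, for the
function $f(x)f(y)$. Let $\pi$ be the second projection. By (C), the stalk at
$\bar s$ of the natural map
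\[
R\Gamma(\B^d,\F)\otimes_\Lambda\F\to R\pi_*(\F\boxtimes\F)
\]
is the map $R\Gamma(\B^d,\F)\otimes\F_{\bar s}\to
R\Gamma(\B^d_{C(\bar s)},\F)\otimes\F_{\bar s}$, which is an isomorphism by
(D). The complex $R\Gamma(\B^d,\F)$ is bounded and is a direct sum of shifts of
$\Lambda$. Taking cohomology and using (A), we obtain the K\"unneth formula
\[
H^*(\B^d,\F)\otimes_\Lambda H^*(\B^d,\F)\cong H^*(\B^{2d},\F\boxtimes\F).
\]
If $i>d$, then $2i>2d+1$, so $H^{2i}(\B^{2d},\F\boxtimes\F)=0$ by Step One.
Thus the vector space $H^i(\B^d,\F)$ has zero tensor square, and so it is zero.
\end{proof}

\subsection{Locally constant coefficients}\label{locconst}

\begin{proof}[Proof of Proposition \ref{lisse}]
Suppose first that $\LL=\Lambda$. By the structure theory of \'etale maps of
affinoids \cite[\S1.7]{Hub96}, we can write
\[
\OO(V)=C\langle T_1,\dots,T_d,X_1,\dots,X_m\rangle/(g_1,\dots,g_m),
\]
with $J=\det(\partial g_a/\partial X_b)$ invertible in $\OO(V)$. By Newton's
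method, a sufficiently small perturbation of the $g_a$ gives another such
presentation of the same algebra. After scaling, we may therefore assume that
$g_a\in\OO_C[T,X]$.

Let $R$ be the image of $\OO_C[T,X]$ in $C[T,X]/(g_1,\dots,g_m)$, so that
$\widehat R[\frac1\varpi]=\OO(V)$. Then $J$ divides some $\varpi^N$ in
$\widehat R$. Working modulo $\varpi^{N+1}$, we see that $J$ divides
$\varpi^N(1+\varpi c)$ in $R$ for some $c\in R$, so $J$ is invertible in
$R^h[\frac1\varpi]$. Consequently $R^h[\frac1\varpi]$ is a filtered colimit of
\'etale algebras over $R[\frac1{\varpi J}]$, which is itself \'etale over
$C[T_1,\dots,T_d]$. By Theorem \ref{artin} and passage to the limit,
$H^i(\Spec R^h[\frac1\varpi],\Lambda)=0$ for $i>d$. Now (E) gives
$H^i(V,\Lambda)=0$ for $i>d$.

For general $\LL$ we may assume that $V$ is connected. Take the left resolution
of Lemma \ref{resolve}, with successive kernels $\LL_1,\LL_2,\dots$. The cover
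$Y$ in that lemma is an affinoid \'etale over $\B^d$, so the terms of the
resolution have no cohomology above degree $d$. For $i>d$ this gives
\[
H^i(V,\LL)\cong H^{i+1}(V,\LL_1)\cong H^{i+2}(V,\LL_2)\cong\cdots,
\]
and these groups are eventually zero by (A).
\end{proof}

\subsection{Finiteness}

\begin{proof}[Proof of Theorem \ref{main}.ii]
Recall that $C$ has characteristic zero, that $\F$ is $V(f)$-standard on
$\B^d$, and that finiteness is known in dimensions less than $d$. Since
$\OO(\B^d)$ is factorial, we may take $f$ squarefree, and by (F) we may assume
that it is not a unit. After an automorphism of $\B^d$, Weierstrass preparation
\cite[\S5.2]{BGR} lets us write $\B^d=\B^{d-1}\times\B^1$ and assume that $f$
is a monic polynomial in the last coordinate $T$ with power-bounded
coefficients. The ring $\OO(\B^{d-1})[T]/(f)=\OO(\B^d)/(f)$ is reduced, so the
discriminant $\Delta\in\OO(\B^{d-1})$ of $f$ is nonzero.

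\textbf{Step One.} \emph{Every geometric point $\bar s$ of $\B^{d-1}$ has an
affinoid \'etale neighborhood $S$, with functions
$a_1,\dots,a_k\in\OO(S)^\circ$ and a radius $\rho<1$, such that in
$S\times\B^1$:}
\begin{itemize}
\item[(a)] \emph{the discs $D_i=\{|T-a_i|\le\rho\}$ are pairwise disjoint;}
\item[(b)] \emph{$f$ has no zero on $W=\bigcap_i\{|T-a_i|\ge\rho\}$;}
\item[(c)] \emph{$\F$ is Kummer in the coordinate $T-a_i$ on
$W\cap D_i=\{|T-a_i|=\rho\}$.}
\end{itemize}

The roots of $f$ at $\bar s$ are separable algebraic over the residue field of
the underlying point, and they have absolute value at most $1$. On a suitable
\'etale neighborhood $S$, the distinct roots are therefore the values of
functions $a_i\in\OO(S)^\circ$. Let $e_i$ be their multiplicities, and put
$g=\prod_i(T-a_i)^{e_i}$. The coefficients of $f-g$ vanish at $\bar s$.

Choose $\rho<1$ smaller than all distances between the roots in $C(\bar s)$. By
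Theorem \ref{ret}, we can take it so small that the fiber of $\F$ at $\bar s$
is Kummer on the disc of radius $\rho$ about each root. Shrink $S$ until
$|a_i-a_j|>\rho$ everywhere for $i\neq j$, and until the coefficients of $f-g$
have absolute value less than $\rho^{\deg f}$ everywhere. The first condition
gives (a). The second gives (b), because $|g|\ge\rho^{\deg f}>|f-g|$ on $W$.
Lemma \ref{spread}.i gives (c) after a further refinement of $S$.

\textbf{Step Two.} \emph{It suffices to prove that $\F$ has finite cohomology
on each $D_i$, whenever $S$ is an affinoid \'etale over $\B^{d-1}$ with data
satisfying \textup{(a)--(c)}.}

Finitely many of the neighborhoods from Step One cover $\B^{d-1}$. Their
iterated fiber products are affinoid and inherit data satisfying (a)--(c). By
the \v Cech spectral sequence, it is enough to show that $\F$ has finite
cohomology on $S\times\B^1$ for each such $S$. This space is covered by $W$ and
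$\coprod_iD_i$. On the smooth affinoids $W$ and $W\cap D_i$, the sheaf $\F$ is
a local system, so its cohomology there is finite by (F). The claim follows by
Mayer--Vietoris.

\textbf{Step Three.} \emph{The sheaf $\F$ has finite cohomology on $D=D_i$.}

Translate so that $a_i=0$. Using (c), glue $\F|_D$ to a Kummer sheaf on the
complementary disc $\{|T|\ge\rho\}\subset S\times\PP^1$. This gives a sheaf
$\G$ on $S\times\PP^1$ and exact sequences
\[
H^q(S\times\PP^1,\G)\to H^q(D,\F)\oplus H^q(\{|T|\ge\rho\},\G)\to
H^q(\{|T|=\rho\},\F).
\]
The last group is finite by (F), so it remains to treat the first.

The sheaf $\G$ is $Z$-standard for $Z=(V(f)\cap D)\sqcup(S\times\{\infty\})$.
By (a) and (b), the subspace $V(f)\cap D$ is open and closed in
$V(f)\subset S\times\B^1$. It is therefore finite over $S$, and \'etale outside
$S_0=V(\Delta)\subset S$. Let $\G'\subset\G$ be the extension by zero of the
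restriction of $\G$ to $(S\smallsetminus S_0)\times\PP^1$.

The quotient $\G/\G'$ is a Zariski-constructible sheaf on $S_0\times\PP^1$.
Since $\Delta\ne0$ and $S$ is \'etale over $\B^{d-1}$, this space has dimension
less than $d$. It is a union of two affinoids with affinoid intersection, so
$\G/\G'$ has finite cohomology by induction.

Finally, let $\pi:S\times\PP^1\to S$ be the projection. The sheaves
$R^q\pi_*\G'$ are zero on $S_0$ by (C), and they are local systems on
$S\smallsetminus S_0$ by Proposition \ref{line}. They are thus
Zariski-constructible on the affinoid $S$, which has dimension less than $d$.
By induction and the Leray spectral sequence, $\G'$ has finite cohomology.
Hence so does $\G$.
\end{proof}

\end{document}
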